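\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cG{\mathcal{G}}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\dist{dist}

\begin{document}

\title{Uniformly bounded spherical harmonics that are quantum ergodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $d\ge3$ the sphere $S^d$ has an orthonormal basis of real
spherical harmonics that is both uniformly bounded and quantum uniquely ergodic.
Previously not even a single sequence of eigenfunctions was known to be bounded and
quantum ergodic, on any manifold of dimension at least two; Han had obtained one on $S^2$
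conditionally. We also construct equidistributed families of $\asymp\delta^{1-d}$ great
circles in $S^d$, $d\ge3$, whose $\delta$-neighborhoods have bounded overlap.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Give $S^d\subset\R^{d+1}$ its invariant probability measure, and let $H_\ell$ be the space
of real spherical harmonics of degree~$\ell$. A sequence $f_k$ of $L^2$-normalized Laplace
eigenfunctions is \emph{uniformly bounded} if $\sup_k\|f_k\|_\infty<\infty$. It is
\emph{quantum ergodic} if, for every classical pseudodifferential operator $A$ of order zero,
$\langle Af_k,f_k\rangle$ tends to the average of the principal symbol of $A$ over the unit
cosphere bundle. An eigenbasis is \emph{quantum uniquely ergodic} if the whole basis,
listed by increasing eigenvalue, is a quantum ergodic sequence.

Each property can be achieved separately. A random basis of spherical harmonics is almost surely
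quantum uniquely ergodic, but its sup norms have order $\sqrt{\log\ell}$, see~\cite{Z92,V97,BL13}.
Toth and Zelditch~\cite{TZ02} asked which manifolds have a uniformly bounded eigenbasis.
Bourgain~\cite{B85,B16} used the Rudin--Shapiro sequence to find bounded bases for the
holomorphic harmonics on $S^3$ and $S^5$, and this has now been done on all odd-dimensional
spheres~\cite{GFR26,WZZ26}. Very recently He, Wang, Zhang and Zhu~\cite{HWZZ26} found uniformly
bounded bases of the full spaces $H_\ell$ for all $d\ge3$ (see also~\cite{U26}).

Having both properties at once is another matter. The exponentials on a torus are bounded, but
each has only one direction of oscillation, and Han~\cite{H24} showed that Bourgain's
harmonics on $S^3$ are not quantum ergodic either. The following question is left open in~\cite{H22}.

\begin{problem}\label{p:han}
Is there a compact Riemannian manifold of dimension at least two with a sequence of
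eigenfunctions that is uniformly bounded and quantum ergodic?
\end{problem}

Han~\cite{H22} showed that $S^2$ is such a manifold \emph{if} it carries certain point configurations,
whose existence is unknown. Unconditionally his construction gives the bound
$O(\log\ell/\log\log\ell)$, so to our knowledge the best bound for quantum ergodic harmonics has
remained the $O(\sqrt{\log\ell})$ given by random ones. We answer Problem~\ref{p:han}
affirmatively, and with a complete basis.

\begin{theorem}\label{t:main}
For every\/ $d\ge3$ there are a constant\/ $C_d$ and orthonormal bases of the spaces\/ $H_\ell$,
$\ell\ge0$, all of whose members satisfy\/ $\|f\|_\infty\le C_d$, and whose union is quantum uniquely ergodic.
\end{theorem}

The geometric input is the higher-dimensional form of the hypothesis in~\cite{H22}, which goes back to a
question of Bourgain.

\begin{theorem}\label{t:circles}
Let\/ $d\ge3$. For small\/ $\delta>0$ there are sets\/ $X_\delta$ of great circles in\/ $S^d$, with\/
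$|X_\delta|\asymp\delta^{1-d}$, which equidistribute in the space of great circles as\/ $\delta\to0$, and such that
for each fixed\/ $K$ every point of\/ $S^d$ is within distance\/ $K\delta$ of\/ $O_K(1)$ members of\/ $X_\delta$.
\end{theorem}

Our proofs need two directions transverse to a great circle, and we do not settle the case $d=2$ of either theorem.

Balister~\cite{Bal19} replaces the sup norm by a square function, the $L$-norm,
which the Rudin--Shapiro recursion preserves exactly. The resulting bound for
Rudin--Shapiro sums over arbitrary intervals gives flat bases on small pieces of phase space. A similar norm,
applied to subspaces, controls everything that has to be discarded when these pieces are sorted into
equidistributed families.

Several other ingredients are borrowed. Twisting a Fourier basis by Rudin--Shapiro signs is due to
Bourgain~\cite{B85}. Correcting nearly orthogonal peak functions by their Gram matrix and then applying a Fourier
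matrix is the method of Shiffman~\cite{S15} and of Marzo and Ortega-Cerd\`a~\cite{MO15}. Lemma~\ref{l:absorb} is
Olevski\u{\i}'s absorption scheme~\cite{O75}, used also in~\cite{B16}. Gaussian beams and local orthonormal systems
appear in~\cite{HWZZ26} as well, and we claim no novelty for boundedness alone.

Section~\ref{s:norm} collects the tools and states a local decomposition of $H_\ell$, Theorem~\ref{t:tiles}.
Theorems \ref{t:circles} and~\ref{t:main} are proved in Sections \ref{s:circles} and~\ref{s:main},
and Theorem~\ref{t:tiles} in Section~\ref{s:tiles}.

\section{The $L$-norm}\label{s:norm}

Throughout, $D=d-1\ge2$, $H=H_\ell$ and $N=\dim H\asymp\ell^D$. The constants $c,C>0$, and those implied by
$\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $d$ and on any fixed parameters such as test functions.
We assume that $\ell$ is large, as any basis will do for bounded~$\ell$. A quantity is \emph{negligible}
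if it is $O_A(\ell^{-A})$ for every~$A$.

For a finite family of bounded functions on a common domain, put
\[
 \|(f_1,\dots,f_t)\|_L=\sup_x\big(|f_1(x)|^2+\dots+|f_t(x)|^2\big)^{1/2}.
\]
This is unchanged when a unitary matrix is applied to the family, for instance under the step
$(f,g)\mapsto(f+g,f-g)/\sqrt2$. Balister's norm is the case of the pair $(P(z),P(-z))$ on the unit circle.
Define the Rudin--Shapiro signs by $\sigma_0=1$, $\sigma_{2k}=\sigma_k$ and $\sigma_{2k+1}=(-1)^k\sigma_k$. Doubling the
endpoints of a Rudin--Shapiro sum amounts to one such step, and so multiplies its norm by exactly $\sqrt2$. This leads to the following bound.

\begin{proposition}[{\cite{Bal19}}]\label{p:rs}
If\/ $0\le j\le j'$ and\/ $|z|=1$, then\/ $\big|\sum_{j\le k<j'}\sigma_kz^k\big|\le\sqrt{10(j'-j)}$.
\end{proposition}

By unitary invariance we may define $\|E\|_L$, for a subspace $E\subseteq H$, to be the $L$-norm of any orthonormal
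basis of~$E$. It equals the largest sup norm of a unit vector in~$E$. We have $\|H\|_L^2=N$ by symmetry, and
\begin{equation}\label{e:L}
 \dim E\le\|E\|_L^2,\qquad \|E\oplus E'\|_L^2\le\|E\|_L^2+\|E'\|_L^2\quad\text{for }E\perp E'.
\end{equation}

\begin{lemma}\label{l:random}
Every subspace\/ $E\subseteq H$ has an orthonormal basis with\/ $\sum_i\|e_i\|_\infty^2\lesssim\|E\|_L^2\log\ell$.
\end{lemma}
\begin{proof}
Let $e$ be a uniformly random unit vector in $E\ne0$. For fixed $x$, concentration of measure on the unit sphere of $E$ shows that
$|e(x)|>t\|E\|_L/\sqrt{\dim E}$ with probability at most $2\exp(-t^2/2)$. By Bernstein's inequality along great circles,
$\|e\|_\infty$ is at most twice the maximum of $|e|$ on a $(2\ell)^{-1}$-net, which has $O(\ell^d)$ points. Hence the
mean of $\|e\|_\infty^2$ is $O(\|E\|_L^2\log\ell/\dim E)$. Sum this over a Haar-random orthonormal basis.
\end{proof}

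\begin{lemma}\label{l:absorb}
The following hold in any real or complex inner product space.
\begin{itemize}
\item[(a)] Suppose that\/ $e$ and the members of disjoint sets\/ $G_1,\dots,G_k$, with\/ $|G_j|=2^{k-j}$, are orthonormal.
Then their span has an orthonormal basis of vectors
\[
 2^{-k/2}e+\sum_{j=1}^k\pm2^{-j/2}g_j,\qquad g_j\in G_j.
\]
\item[(b)] If\/ $v_1,\dots,v_t$ are orthonormal and\/ $\sum_i\|v_i\|^2\le Kt$ for some other norm\/ $\|\cdot\|$, then their span has an
orthonormal basis with\/ $\|v\|\le7\sqrt K$ for every member\/ $v$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), start with $\{e\}$. For $j=k,k-1,\dots,1$ in turn, match the current $2^{k-j}$ vectors with $G_j$ and replace
each matched pair $(f,g)$ by $(f+g,f-g)/\sqrt2$.

For (b), call $v_i$ large if $\|v_i\|^2>4K$. At most $t/4$ vectors are large. For each large $v_i$ choose $k$ with
$\|v_i\|^2/4K\le2^k<\|v_i\|^2/2K$, and apply (a) using $2^k-1$ vectors that are not large. At most $t/2$ such
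vectors are needed in total, so none has to be used twice. The new vectors have norm at most $2\sqrt K(2+\sqrt2)$.
\end{proof}

We identify a great circle with the plane that it spans. Let $\cG$ be the Grassmannian of planes in $\R^{d+1}$, let
$\mu$ be its invariant probability measure, and use the metric
$\rho(\Pi,\Pi')=\max_{x\in\Pi\cap S^d}\dist(x,\Pi')$, where $\dist$ is Euclidean distance. A ball of radius $t\le1$ has
measure $\asymp t^{2D}$, and the planes within $t$ of a given $x\in S^d$ have measure $O(t^D)$. Consequently
\begin{equation}\label{e:count}
 \text{a $ct$-separated set of planes has $O(t^{-D})$ members within $Ct$ of any $x\in S^d$.}
\end{equation}

If $v,v'$ is an orthonormal basis of $\Pi$ and $\zeta=v+iv'$, then $\phi(x)=c_\ell(\zeta\cdot x)^\ell$ is a complex
spherical harmonic, called a \emph{beam} of~$\Pi$. The dot product is bilinear, and $c_\ell\asymp\ell^{D/4}$ is chosen so that
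$\|\phi\|_2=1$. The plane determines $\phi$ up to a unimodular factor and conjugation. For beams $\phi,\phi'$ of $\Pi,\Pi'$,
\begin{equation}\label{e:beam}
 |\phi(x)|\le c_\ell e^{-\ell\dist(x,\Pi)^2/2},\qquad
 \langle\phi,\phi'\rangle=\big(\tfrac12\zeta\cdot\bar\zeta'\big)^\ell,\qquad
 |\langle\phi,\phi'\rangle|\le e^{-\ell\rho(\Pi,\Pi')^2/4}.
\end{equation}
The first bound is immediate. The identity follows by passing to a Gaussian integral and using Wick's formula, as
$\zeta\cdot\zeta=\zeta'\cdot\zeta'=0$. For the last bound, take $v$ as far as possible from $\Pi'$, which gives
$|\zeta\cdot\bar\zeta'|\le\sqrt{1-\rho^2}+1$.

Choose a beam $\phi_\Pi$ for each $\Pi$, measurably, and write $\hat f(\Pi)=\langle f,\phi_\Pi\rangle$. The complexification
of $H$ is irreducible under $SO(d+1)$, so Schur's orthogonality relations give, for $f,g\in H$,
\begin{equation}\label{e:schur}
 f=N\int\re(\hat f\phi_\Pi)\,d\mu,\qquad
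 \langle f,g\rangle=N\int\re\big(\hat f\,\overline{\hat g}\big)\,d\mu,\qquad
 \int|\phi_\Pi(x)|^2\,d\mu=1.
\end{equation}

From now on, except in Section~\ref{s:circles}, we fix the scales
\[
 s=\lfloor\ell^{1/(20D)}\rfloor,\qquad n=s^2,\qquad\delta=n/\sqrt\ell.
\]
The next result splits almost all of $H$ into pieces attached to small regions of~$\cG$.

\begin{theorem}\label{t:tiles}
There are a finite set of \emph{tiles} $T$, disjoint open sets\/ $R_T\subset\cG$, planes\/ $\Pi_T$, an integer\/ $m\asymp n^{2D}$,
and an orthonormal family\/ $f_{T,\alpha}\in H$, $1\le\alpha\le2m$, with the following properties.
\begin{itemize}
\item[(a)] $R_T$ lies between the balls of radii\/ $c\delta$ and\/ $C\delta$ about\/ $\Pi_T$, and\/ $\mu(R_T)=\mu_0(1+O(1/s))$
with\/ $\mu_0$ independent of\/~$T$. The complement of\/ $\bigcup_TR_T$ has measure\/ $O(1/s)$.
\item[(b)] $\|f_{T,\alpha}\|_\infty\lesssim\delta^{-D/2}$. Moreover\/ $f_{T,\alpha}(x)$ is negligible if\/ $\dist(x,\Pi_T)\ge C\delta$,
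and\/ $\hat f_{T,\alpha}(\Pi)$ is negligible if\/ $\rho(\Pi,\Pi_T)\ge C\delta$.
\item[(c)] The orthogonal complement\/ $E_0$ of the family in\/ $H$ satisfies\/ $\|E_0\|_L^2\lesssim N/s$.
\end{itemize}
\end{theorem}

The proof is given in Section~\ref{s:tiles}.

\section{Proof of Theorem~\ref{t:circles}}\label{s:circles}

Write points of $\R^{d+1}=\C\times\R^D$ as $x=(u,y)$. The planes
\[
 \Pi[w]=\{(u,\re(\bar uw)):u\in\C\},\qquad w\in\C^D,
\]
form a chart of $\cG$. We therefore look for a set of $w$ that is spread throughout a box, but whose projections
$w\mapsto\re(\bar uw)$ are all nearly injective.

Let $'$ denote conjugation in $\Z[\sqrt2]$, and define a lattice in $\C^2$ by
\[
 \Lambda=\{(\alpha+3i\beta',\ \beta+i\alpha'):\alpha,\beta\in\Z[\sqrt2]\}.
\]
A \emph{reflection} will mean a map that conjugates some, possibly none, of the coordinates. If $(z_1,z_2)$ is a nonzero point of any reflection
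of $\Lambda$, then
\begin{equation}\label{e:det}
 |\im(\bar z_1z_2)|=|\alpha\alpha'\pm3\beta\beta'|\ge1.
\end{equation}
Indeed, $3$ is inert in $\Z[\sqrt2]$, so it divides a nonzero norm to an even power, and the integer $\alpha\alpha'\pm3\beta\beta'$ cannot vanish.
This is the usual norm form of a quaternion division algebra, exploited in a similar way in space-time coding~\cite{BR03}.

\begin{lemma}\label{l:pair}
Let\/ $\lambda,K\ge1$, $|u|=1$ and\/ $y\in\R^2$. Any translate of a reflection of\/ $\sqrt\lambda\Lambda$ has\/ $O(K^4)$ points with\/
$|z_j|\le K\lambda$ and\/ $|\re(\bar uz_j)-y_j|\le K$ for\/ $j=1,2$.
\end{lemma}
\begin{proof}
Multiplying both coordinates by $\bar u$ preserves $\im(\bar z_1z_2)$. After this, cover the region by $O(K^4)$ boxes with sides
$1/2$ in the two real directions and $\lambda/2$ in the two imaginary directions. The difference of two points in one box has
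$|\im(\bar z_1z_2)|\le\lambda/2$, so by \eqref{e:det} a box contains at most one of our points.
\end{proof}

To pass from two coordinates to $D$, which may be odd, we split each coordinate into two digits. Let $\lambda\ge2$ be an integer.
Write $z\in\Z[i]^D$ as $z_j=\lambda c_j+e_j$, where $c_j,e_j\in\Z[i]$ and $0\le\re e_j,\im e_j<\lambda$, and arrange the $2D$ digits in the $D$ pairs
\begin{equation}\label{e:pairs}
 (c_1,c_2),\ (e_2,c_3),\ (e_3,c_4),\ \dots,\ (e_{D-1},c_D),\ (e_D,e_1).
\end{equation}
For $D=2$ these are just $(c_1,c_2)$ and $(e_2,e_1)$. A \emph{bundle} is a set of points $z\in\Z[i]^D$ with all $|z_j|\le2\lambda^2$, such that for
each $k$ the $k$th pair stays within distance $1$ of one fixed translate of $\sqrt\lambda\Lambda$.

\begin{lemma}\label{l:bundle}
The points of\/ $\Z[i]^D$ with all\/ $|z_j|\le2\lambda^2$ can be partitioned into\/ $O(\lambda^{2D})$ bundles. If\/ $Y$ is a bundle,
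$\tau$ is a reflection, $|u|=1$, $y\in\R^D$ and\/ $K\ge1$, then
\[
 \#\{z\in Y:|\re(\bar u\,\tau z)-y|\le K\}\lesssim K^{4D}.
\]
\end{lemma}
\begin{proof}
Every point of $\C^2$ is within $1$ of $\sqrt\lambda\Lambda+t$ for some $t\in\Z[i]^2$ with $|t|\lesssim\sqrt\lambda$. There are
$O(\lambda^2)$ such $t$, and the first statement follows.

For the second, let $\pi_j$ be the map $z_j\mapsto\re(\bar u(\tau z)_j)$. The hypothesis on $z$ determines each $\pi_j(c_j)$ to within $O(K)$.
Once $c_j$ is known, it also determines $\pi_j(e_j)$ to within~$K$. Now choose the pairs \eqref{e:pairs} from left to right. At each
stage the projections of both digits are known to within $O(K)$, and both digits are $O(\lambda)$. By Lemma~\ref{l:pair} there are
$O(K^4)$ choices for the nearby point of the translated lattice, and hence $O(K^4)$ choices for the pair.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:circles}]
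Take $\lambda=\lceil\delta^{-1/2}\rceil$. Round each point of $\sqrt\lambda\Lambda$ to a nearest point of $\Z[i]^2$, and let $Y$ be the bundle of all $z$ such that
$-\lambda\le\re c_j,\im c_j<\lambda$ and each pair \eqref{e:pairs} is one of these rounded points. The mesh of $\sqrt\lambda\Lambda$ is $o(\lambda)$,
the pairs vary independently, and $z_j/\lambda^2=c_j/\lambda+O(1/\lambda)$. Thus $|Y|\asymp\lambda^{2D}\asymp\delta^{-D}$, and the
points $w=z/\lambda^2$ equidistribute in the cube $[-1,1]^{2D}$.

Suppose that $x=(u,y)\in S^d$ is within $K\delta$ of $\Pi[w]$, with $w$ in this cube. Then $|\re(\bar uw)-y|\lesssim K\delta$, which for small $\delta$ forces
$|u|\gtrsim1$. Multiplying by $\lambda^2/|u|$ and applying Lemma~\ref{l:bundle}, we see that this happens for only $O_K(1)$ points of~$Y$.

Finitely many rotations of the image of the open cube cover $\cG$. The union $X'$ of the corresponding rotations of
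$\{\Pi[z/\lambda^2]:z\in Y\}$ has the required bound on overlaps, and there is a constant $c>0$ such that
$\liminf_{\delta\to0}\delta^D|X'\cap U|\ge2c\mu(U)$ for every open set~$U$. Partition $\cG$, up to a null set, into finitely many
open sets $U$ of diameter at most~$\epsilon$, and keep $\lfloor c\delta^{-D}\mu(U)\rfloor$ planes of $X'$ from each.
If $\epsilon\to0$ sufficiently slowly as $\delta\to0$, the planes kept form the required set~$X_\delta$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

For $f\in H$ let $\nu_f$ be the measure $N|\hat f|^2\,d\mu$ on $\cG$. It has mass $\|f\|_2^2$ by \eqref{e:schur}.
The following criterion is of a standard kind, and we include a proof.

\begin{lemma}\label{l:qe}
A sequence of unit vectors\/ $f\in H_\ell$, with\/ $\ell\to\infty$, is quantum ergodic if\/ $\nu_f\to\mu$ weakly.
\end{lemma}
\begin{proof}
After passing to a subsequence, $\langle Af,f\rangle$ converges to the integral of the principal symbol of $A$ against a probability measure
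$\varpi$ on the cosphere bundle, and $\varpi$ is invariant under the geodesic flow (see~\cite[Chapter~5]{Zw12}). We must show that $\varpi$ is Liouville
measure. For a skew-symmetric matrix $Z$ put $m_Z(x,\xi)=\xi\cdot Zx$. These functions are constant on oriented great circles and separate them.
By the Stone--Weierstrass theorem it suffices to find the integral of each product $m_{Z_1}\cdots m_{Z_r}$.

Define the self-adjoint operator $(L_Zf)(x)=(i\ell)^{-1}\nabla f(x)\cdot Zx$ on the complexification of~$H$. Up to a factor $1+O(1/\ell)$, it is the
restriction of a fixed operator of order zero with principal symbol~$m_Z$. For $\gamma\in SO(d+1)$ with first two columns $v,v'$, let $\phi_\gamma$ be
the beam with $\zeta=v+iv'$, and put $m_Z(\gamma)=m_Z(v,v')$. Differentiation gives
\[
 L_Z\phi_\gamma=m_Z(\gamma)\phi_\gamma+\sum_{j=1}^Db_j(\gamma)\,\chi_j\circ\gamma^{-1},\qquad \chi_j(u,y)=c_\ell u^{\ell-1}y_j,
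\]
where $b_j(\gamma)=O(1)$. Each $\chi_j$ is a harmonic of degree $\ell$ with $\|\chi_j\|_2=O(\ell^{-1/2})$. By Schur orthogonality, the map
$(Uf)(\gamma)=\sqrt N\langle f,\phi_\gamma\rangle$ is an isometry into $L^2(SO(d+1))$, and $\|UL_Z-m_ZU\|=O(\ell^{-1/2})$. Iterating,
\[
 \langle L_{Z_1}\cdots L_{Z_r}f,f\rangle=\int m_{Z_1}\cdots m_{Z_r}|Uf|^2\,d\gamma+O(\ell^{-1/2}).
\]
Since $f$ is real, $|Uf(\gamma)|$ depends only on the plane spanned by $v$ and $v'$. For odd $r$ the integral therefore vanishes, as does the Liouville average.
For even $r$ the product is a continuous function on $\cG$, and its integral against $\nu_f$ tends to its Liouville average.
\end{proof}

Take the family given by Theorem~\ref{t:tiles}. For $f$ in its span, let $f_T$ be the component of $f$ in the span of $f_{T,1},\dots,f_{T,2m}$.

\begin{lemma}\label{l:mass}
If\/ $f$ lies in the span of the family, $\|f\|_2\le1$, and\/ $a$ is a fixed real Lipschitz function on\/ $\cG$, then\/
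$\int a\,d\nu_f=\sum_Ta(\Pi_T)\|f_T\|_2^2+O(\delta)$.
\end{lemma}
\begin{proof}
Let $g=\sum_Ta(\Pi_T)f_T$, so that $a\hat f-\hat g=\sum_T(a-a(\Pi_T))\hat f_T$. The term indexed by $T$ is negligible outside the ball of radius $C\delta$
about $\Pi_T$, and inside this ball it is $O(\delta|\hat f_T|)$. These balls have bounded overlap by Theorem~\ref{t:tiles}(a). Hence
$N\int|a\hat f-\hat g|^2\,d\mu\lesssim\delta^2$, and \eqref{e:schur} gives $\int a\,d\nu_f=\langle g,f\rangle+O(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $X=X_\delta$ be as in Theorem~\ref{t:circles}, and put
\[
 \eta=s^{-1/2},\qquad J=\Big\lfloor\frac{(1-\eta)m}{\mu_0|X|}\Big\rfloor\asymp m\delta^{-D}.
\]
We shall repeatedly use $m\delta^{-2D}\asymp N$. Choose independent Haar-random rotations $\gamma_1,\dots,\gamma_J$.
A \emph{hit} on the tile $T$ is a pair $(j,\Pi)$ with $\Pi\in X$ and $\gamma_j\Pi\in R_T$.

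All the planes in $R_T$ pass within $C\delta$ of one point of $S^d$, so each $j$ contributes $O(1)$ hits on~$T$. The expected number of hits on $T$ is
$J|X|\mu(R_T)=(1-\eta+o(\eta))m$. By Chernoff's inequality, the number of hits lies between $(1-2\eta)m$ and $m$ except with probability
$2\exp(-c\eta^2m)$, which is negligible. Call $j$ \emph{bad} if more than $\eta|X|$ planes of $\gamma_jX$ lie outside $\bigcup_TR_T$, and \emph{good} otherwise.
This complement has measure $O(\eta^2)$, so each $j$ is bad with probability $O(\eta)$, by Markov's inequality. We may thus fix the rotations so that
every tile has between $(1-2\eta)m$ and $m$ hits, and $O(\eta J)$ indices are bad.

Arrange the $2m$ functions of each tile in $m$ pairs, and assign a different pair to each hit on that tile. Let $(f_1,f_1'),\dots,(f_t,f_t')$ be the pairs
assigned to the hits with a given index~$j$; we call them the $j$th \emph{group}. Theorems \ref{t:circles} and~\ref{t:tiles}(b) give
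\begin{equation}\label{e:group}
 \sum_{k=1}^t\big(|f_k(x)|+|f_k'(x)|\big)\lesssim\delta^{-D/2}\qquad\text{for all }x\in S^d.
\end{equation}
If $j$ is good, replace the group by the real and imaginary parts of
\[
 t^{-1/2}\sum_{k=1}^te^{2\pi ikh/t}(f_k+if_k'),\qquad h=1,\dots,t.
\]
These $2t$ functions, which we call \emph{good}, form an orthonormal basis for the span of the group. They are $O(1)$ by \eqref{e:group}, since
$t\ge(1-\eta)|X|\asymp\delta^{-D}$. A good function $g$ has mass exactly $1/t$ on each pair in its group. So for any fixed Lipschitz function~$a$,
\begin{equation}\label{e:equi}
 \sum_Ta(\Pi_T)\|g_T\|_2^2=\frac1{|X|}\sum_{\Pi\in X}a(\gamma_j\Pi)+O(\eta+\delta)=\int a\,d\mu+o(1).
\end{equation}
The error is uniform in $g$, because the rotations of $a$ form an equicontinuous family.

Let $E$ be the orthogonal complement of the good functions in~$H$. It is the orthogonal sum of $E_0$, the span $E_1$ of the unassigned pairs, and the span $E_2$
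of the bad groups. Each tile has at most $2\eta m$ unassigned pairs, so \eqref{e:count} and Theorem~\ref{t:tiles}(b) give
$\|E_1\|_L^2\lesssim\delta^{-D}\cdot\eta m\cdot\delta^{-D}$. Also $\|E_2\|_L^2\lesssim\eta J\delta^{-D}$ by \eqref{e:group}. Hence
$\|E\|_L^2\lesssim\eta N$ by \eqref{e:L}, and Lemma~\ref{l:random} provides an orthonormal basis $(e_i)$ of $E$ with
\[
 \sum_i\|e_i\|_\infty^2\lesssim\eta N\log\ell.
\]

It remains to absorb the $e_i$. Let $k_i$ be the least integer with $2^{k_i}\ge\|e_i\|_\infty^2\log\ell$. As $1\le\|e_i\|_\infty^2\le N$, we have
$2^{k_i}\ge\log\ell$ and $k_i\le k^*$ for some integer $k^*\asymp\log\ell$. Divide the good groups as evenly as possible into $k^*$ classes. Each class contains
$\gtrsim N/\log\ell$ good functions, whereas
\[
 \sum_i2^{k_i}\lesssim\eta N\log^2\ell=o(N/\log\ell).
\]
We can therefore apply Lemma~\ref{l:absorb}(a) to every $e_i$, with $k=k_i$, taking $G_j$ from the $j$th class and never using a good function twice.
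Together with the unused good functions, this gives an orthonormal basis of~$H$.

Each new basis vector has the form $f=2^{-k/2}e+g$, with $g=\sum_{j\le k}\pm2^{-j/2}g_j$. The choice of $k$ gives $\|f\|_\infty=O(1)$ and
$\|f-g\|_2\le(\log\ell)^{-1/2}$. The $g_j$ come from different groups, so their components in any one tile are orthogonal, and
$\|g_T\|_2^2=\sum_j2^{-j}\|(g_j)_T\|_2^2$. Thus \eqref{e:equi} holds for $g$ too. By Lemma~\ref{l:mass}, $\int a\,d\nu_f=\int a\,d\mu+o(1)$
uniformly over the whole basis, and Lemma~\ref{l:qe} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{t:tiles}}\label{s:tiles}

We construct the functions first in a flat model, and then transfer them to the sphere. For $z=a+ib\in\C$ put
$g_z(t)=2^{1/4}\exp(-\pi(t-a)^2+2\pi ibt-\pi iab)$, and for $z\in\C^D$ put $g_z=g_{z_1}\otimes\dots\otimes g_{z_D}\in L^2(\R^D)$. Then
\begin{equation}\label{e:gram}
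 \langle g_z,g_{z'}\rangle=\exp\big(\pi z\cdot\bar z'-\tfrac\pi2|z|^2-\tfrac\pi2|z'|^2\big).
\end{equation}
The map $Wv(z)=\langle v,g_z\rangle$ is an isometry from $L^2(\R^D)$ into $L^2(\C^D)$, with adjoint $W^*F=\int F(z)g_z\,dz$.
For each $z_0$ there is a unitary time-frequency shift taking every $g_z$ to a unimodular multiple of $g_{z+z_0}$.

By a \emph{weight} we mean a function
\[
 \omega(z)=\exp\Big(-\sum_j|\re(\bar uz_j)-y_j|\Big),\qquad |u|=1,\ y\in\R^D.
\]
Put $\|v\|_*=\sup_\omega\int|Wv|\,\omega\,dz$. This norm is invariant under time-frequency shifts, and is submultiplicative under tensor products.

Partition $\{1,\dots,D\}$ into blocks of size two, with one block of size three if $D$ is odd. Let $j\mapsto j^+$ permute each block cyclically.
Writing $z_j=a_j+ib_j$, we use the $2D$ orthonormal real \emph{coordinates} $(a_j\pm b_{j^+})/\sqrt2$. Let $Q(t)$ be the cube on which all these coordinates lie in $[-t,t]$.
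It is invariant under reflections. Moreover, for any weight $\omega$, any one coordinate $\xi$, and any measurable $I\subset\R$,
\begin{equation}\label{e:trans}
 \int_{Q(t)\cap\{\xi\in I\}}\omega\,dz\lesssim|I|\,t^{D-1}.
\end{equation}
To see this, fix $\re(\bar uz)$. Since $j^+\ne j$, the coordinate $\xi$ is an affine function of $\im(\bar uz)$ whose gradient has length $1/\sqrt2$.
Integrate first over $\im(\bar uz)$ and then over $\re(\bar uz)$.

\begin{lemma}\label{l:model}
There is a complex subspace\/ $V\subset L^2(\R^D)$ of dimension\/ $m\asymp n^{2D}$ such that
\begin{itemize}
\item[(a)] $V$ has an orthonormal basis whose members satisfy\/ $\|v\|_*\lesssim n^{-D/2}$;
\item[(b)] for every unit vector\/ $v\in V$, the\/ $L^2$-norm of\/ $Wv$ outside\/ $Q(n-s)$ is negligible;
\item[(c)] the distance from\/ $g_z$ to\/ $V$ is negligible for\/ $z\in Q(n-3s)$.
\end{itemize}
\end{lemma}
\begin{proof}
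The three properties pass to tensor products, so it is enough to treat a single block. Put $r=n-2s$. Since dimensions and volumes are polynomial in $n$,
it is enough to check (b) on an orthonormal basis.

We use the local cosine basis of Coifman and Meyer~\cite{CM91}: there is a smooth compactly supported $\beta_0$ such that the functions
$\sqrt2\,\beta_0(t-j)\cos(\pi(k+\frac12)(t-j))$, for integers $j$ and $k\ge0$, form an orthonormal basis of $L^2(\R)$. Give this function the \emph{label}
$j+i\lfloor k/2\rfloor$. Integration by parts shows that a tensor product $w$ of such functions, with vector of labels $\kappa$, satisfies
\begin{equation}\label{e:cos}
 |Ww(z)|\lesssim_A\sum_\tau(1+|z-\tau\kappa|)^{-A},
\end{equation}
where $\tau$ runs over the reflections. Hence, for any reflection-invariant cube with half-side~$r$, the span of the $w$ labeled in that cube satisfies (b) and (c) for the concentric
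cubes with half-sides $r+s$ and $r-s$.

First consider a block of size two. Put $p=(z_1+iz_2)/\sqrt2$ and $q=(z_1-iz_2)/\sqrt2$. This change of variables is unitary, so by \eqref{e:gram} we may identify $g_z$
with $g_p\otimes g_q$. The cube $Q(t)$ becomes the product of the squares of half-side $t$ in $p$ and~$q$. Also
\[
 \re(\bar uz_1)+i\re(\bar uz_2)=(\bar up+u\bar q)/\sqrt2,
\]
so $\int\omega\,dp=O(1)$ for each~$q$. It follows that $\|v\otimes w\|_*\lesssim\|Wv\|_\infty\|Ww\|_1$. In the variable $q$ we take the local cosine functions labeled in the
square of half-side~$r$, for which $\|Ww\|_1=O(1)$.

In the variable $p$ we use Rudin--Shapiro sums. Choose a real smooth $\beta$, with derivatives bounded independently of~$r$, that equals $1$ on $[-r+1,r-1]$, vanishes outside
$[-r-1,r+1]$, and satisfies $\sum_j\beta(t+2rj)^2=1$. The functions $e_k(t)=(2r)^{-1/2}\beta(t)e^{\pi ikt/r}$, $k\in\Z$, are orthonormal. Their closed span contains every $L^2$ function
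supported on $[-r+1,r-1]$, as such a function is $\beta$ times its $2r$-periodization. For $p=a+ib$,
\[
 We_k(p)=(2r)^{-1/2}e^{-\pi iab}e^{\pi ika/r}B_a\Big(\frac k{2r}-b\Big),\qquad
 B_a(\xi)=2^{1/4}\int\beta(a+t)e^{-\pi t^2+2\pi i\xi t}\,dt,
\]
and $|B_a(\xi)|+|B_a'(\xi)|\lesssim_A(1+|\xi|+\max\{|a|-r,0\})^{-A}$. If $|a|\le r-s$, the part of $g_p$ outside $[-r+1,r-1]$ is negligible.
These facts give (b) and (c) for the span of the $e_k$ with $-2r^2\le k<2r^2$. This span has the orthonormal basis
\[
 v_j=\frac1{2r}\sum_{-2r^2\le k<2r^2}\sigma_{k+2r^2}\,e^{2\pi ijk/(4r^2)}e_k,\qquad0\le j<4r^2.
\]
Up to a unimodular factor, $Wv_j(p)$ equals $(2r)^{-3/2}\sum_k\sigma_{k+2r^2}\,\vartheta^kB_a(k/(2r)-b)$ for some $|\vartheta|=1$. Cut the sum into intervals of $2r$ terms.
On each of them the argument of $B_a$ stays in an interval of length one. By partial summation and Proposition~\ref{p:rs}, the contribution is at most $\sqrt{20r}$ times
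$\sup|B_a|+\sup|B_a'|$ over that interval. These suprema have bounded sum, so $\|Wv_j\|_\infty\lesssim1/r$. The products $v_j\otimes w$ therefore satisfy (a).

Now consider a block of size three. Let $V$ be spanned by the local cosine products labeled in $Q(r)$, so that $\dim V\asymp n^6$ and (b) and (c) hold.
At most eight functions share a label. By Lemma~\ref{l:bundle}, with $D=3$ and $\lambda=s$, the labels fall into $O(n^3)$ bundles. For a bundle $Y$ and a weight $\omega$,
\eqref{e:cos} and Lemma~\ref{l:bundle} give
\[
 \sum_{w\text{ labeled in }Y}\int|Ww|\,\omega\,dz\lesssim\sum_\tau\sum_{\kappa\in Y}\big(1+|\re(\bar u\,\tau\kappa)-y|\big)^{-13}\lesssim1.
\]
If there are $t$ functions labeled in $Y$, the unitary Fourier matrix turns them into $t$ orthonormal functions with $\|\cdot\|_*\lesssim t^{-1/2}$.
So $V$ has an orthonormal basis with $\sum\|v\|_*^2\lesssim n^3$, and Lemma~\ref{l:absorb}(b) yields (a).
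\end{proof}

We next compare beams with the $g_z$. Let $\zeta_0=(1,i,0,\dots,0)$, and for small $w\in\C^D$ put
\[
 \zeta(w)=\zeta_0+\sqrt2\,(0,0,w)-\tfrac12(w\cdot w)\bar\zeta_0.
\]
Direct calculation gives
\begin{equation}\label{e:zeta}
 \zeta(w)\cdot\zeta(w')=-(w-w')\cdot(w-w'),\qquad
 \tfrac12\zeta(w)\cdot\overline{\zeta(w')}=1+w\cdot\bar w'+\tfrac14(w\cdot w)\overline{(w'\cdot w')}.
\end{equation}
In particular $\zeta(w)\cdot\zeta(w)=0$, so a positive multiple of $\zeta(w)$ defines a beam. Its plane is
\[
 \big\{\big(t-\tfrac12\bar t\,w\cdot w,\ \sqrt2\re(\bar tw)\big):t\in\C\big\},
\]
which is the graph of a map $u\mapsto\sqrt2\re(\bar uw)+O(|w|^3|u|)$. Thus $w$ is a smooth chart on a fixed neighborhood in~$\cG$. Write $\phi_z$ for the beam
and $\psi(z)$ for the plane with $w=z\sqrt{\pi/\ell}$. On this neighborhood, $\rho(\psi(z),\psi(z'))\asymp|z-z'|/\sqrt\ell$ and $N\,d\mu\asymp dz$.

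Suppose that $|z|,|z'|\lesssim n^2$. By \eqref{e:beam}, \eqref{e:gram} and \eqref{e:zeta},
\begin{equation}\label{e:approx}
 \langle\phi_z,\phi_{z'}\rangle=\langle g_z,g_{z'}\rangle+O(n^8/\ell),\qquad|\langle\phi_z,\bar\phi_{z'}\rangle|\le2^{-\ell}.
\end{equation}
Moreover, for each $x=(u,y)\in S^d$ there is a weight $\omega$ such that, for all these $z$,
\begin{equation}\label{e:weight}
 |\phi_z(x)|\lesssim\ell^{D/4}\omega(z).
\end{equation}
Indeed, the description of the plane gives $\big|\re(\bar uz)-y\sqrt{\ell/(2\pi)}\big|\lesssim\sqrt\ell\dist(x,\psi(z))+1$. If $|u|\ge1/2$, divide by $|u|$ and use \eqref{e:beam}.
If $|u|<1/2$, then $\phi_z(x)$ is exponentially small in~$\ell$, and any weight with $y=0$ will do.

\begin{proof}[Proof of Theorem~\ref{t:tiles}]
Choose a maximal $n\delta$-separated sequence of planes $\Pi_1,\Pi_2,\dots$. Rotate the chart to each $\Pi_i$, obtaining planes $\psi_i(z)$ and beams $\phi_{i,z}$ with
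$\psi_i(0)=\Pi_i$. Cover $\C^D$ by the grid of translates of $Q(n)$ whose centers have coordinates in $2n\Z$. Let $B=Q(R)$, where $R\asymp n^2$ is an odd multiple of $n$
large enough that $\psi_i(B)$ contains the ball of radius $n\delta$ about~$\Pi_i$. The sets $\psi_i(B)$ then cover~$\cG$.

A tile is a pair $T=(i,Q)$, where $Q\subseteq B$ is a grid cube and $\psi_i(Q)$ is disjoint from $\psi_j(B)$ for all $j<i$. Let $R_T$ be the image of the interior of $Q$, let $\Pi_T$ be the image of its
center, and write $\phi_{T,z}=\phi_{i,z}$. Let $Q_T'$ and $Q_T''$ be the cubes concentric with $Q$ of half-sides $n-s$ and $n-3s$. The sets $R_T$ are disjoint, and $R_T$ contains the
$cs/\sqrt\ell$-neighborhood of $\psi_i(Q_T')$. The density of $\mu$ in the chart is constant on $B$ up to a factor $1+O(n^2/\sqrt\ell)$. This proves (a), apart from its last sentence.

Let $\Omega$ be the union of the sets $\psi_i(Q_T'')$. We claim that
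\begin{equation}\label{e:gaps}
 \int_{\cG\setminus\Omega}|\phi_\Pi(x)|^2\,d\mu\lesssim1/s\qquad\text{for every }x\in S^d.
\end{equation}
Given $\Pi\notin\Omega$, take the least $i$ such that $\Pi=\psi_i(z)$ with $z\in B$, and let $Q\subseteq B$ be a grid cube containing~$z$. If $(i,Q)$ is a tile, some coordinate of $z$ is within
$3s$ of an odd multiple of~$n$. Otherwise $\Pi$ is within $C\delta$ of some $\psi_j(B)$, $j<i$, without belonging to it. Then $\Pi=\psi_j(z')$, where $z'\in Q(2R)$ has a coordinate within $Cn$ of~$\pm R$.
In both cases $\Pi$ is the image, in one of the charts, of a point of $Q(2R)$ with a coordinate in a fixed set $I$ of measure $O(ns)=O(n^2/s)$.

By \eqref{e:trans} and \eqref{e:weight}, the integral of $|\phi_{i,z}(x)|^2\,dz$ over these points is $O(\ell^{D/2}n^{2D}/s)$. It is negligible unless $\dist(x,\Pi_i)\le Cn\delta$, and by \eqref{e:count} this holds for
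$O(\ell^{D/2}n^{-2D})$ values of~$i$. Since $N\,d\mu\asymp dz$, we obtain \eqref{e:gaps}. Averaging it over $x$ gives $\mu(\cG\setminus\Omega)\lesssim1/s$, which finishes (a).

For a family $F=(F_T)$ with $F_T\in L^2(Q_T')$, put $\|F\|^2=\sum_T\|F_T\|^2$ and
\[
 \Phi F=\sqrt2\re\sum_T\int_{Q_T'}F_T(z)\phi_{T,z}\,dz\in H.
\]
Expand $\|\Phi F\|_2^2$ using $2(\re h)^2=|h|^2+\re h^2$. By \eqref{e:beam}, inner products between beams of different tiles, or their conjugates, are at most $e^{-cs^2}$. The total volume of the cubes is $O(N)$, so these terms are negligible.
Within a tile we use \eqref{e:approx}. The result is
\begin{equation}\label{e:phi}
 \Big|\|\Phi F\|_2^2-\sum_T\|W^*F_T\|^2\Big|\lesssim\theta\|F\|^2,\qquad\theta=n^{2D+8}/\ell\le n^{-4D}.
\end{equation}

Let $V_T$ be the space of Lemma~\ref{l:model}, shifted to the center of the cube of~$T$. For $v=(v_T)\in\bigoplus_TV_T$ put $\Psi v=\Phi\big((1_{Q_T'}Wv_T)_T\big)$. By Lemma~\ref{l:model}(b) and \eqref{e:phi},
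the real-linear map $\Psi$ satisfies $\|\Psi v\|_2^2=(1+O(\theta))\|v\|^2$. The basis of Lemma~\ref{l:model}(a), together with its multiples by~$i$, is a real orthonormal basis of $V_T$ with $2m$ members.
Let $f^0_{T,\alpha}$ be their images under~$\Psi$. By \eqref{e:weight},
\[
 \|f^0_{T,\alpha}\|_\infty\lesssim\ell^{D/4}n^{-D/2}=\delta^{-D/2}.
\]
Each $f^0_{T,\alpha}$ is a superposition of beams with planes in $R_T$, and $\ell\delta^2=n^2$. So the other two assertions of (b) hold for $f^0_{T,\alpha}$ by \eqref{e:beam}.

The Gram matrix of these functions is $\Gamma=\Gamma_0+\Gamma_1$, where $\Gamma_0$ is block diagonal with one block for each tile, $\|\Gamma_0-I\|\lesssim\theta$, and $\|\Gamma_1\|$ is negligible.
Define the orthonormal family $f_{T,\alpha}$ by applying $\Gamma^{-1/2}$ to the $f^0_{T,\alpha}$. The binomial series shows that $\Gamma^{-1/2}-\Gamma_0^{-1/2}$ is negligible. The matrix $\Gamma_0^{-1/2}$ is block diagonal, and
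each of its rows has $\ell^1$-norm at most $1+O(\theta\sqrt m)=O(1)$. This proves (b).

For (c), let $f$ be a unit vector in $E_0$, so that $f$ is orthogonal to the range of~$\Psi$. Put $F_T(z)=\langle f,\phi_{T,z}\rangle1_{Q_T''}(z)$. Since $f$ is real, $\langle f,\Phi F\rangle=\sqrt2\|F\|^2$.
Let $v_T$ be the orthogonal projection of $W^*F_T$ on $V_T$, and put $F_T'=F_T-1_{Q_T'}Wv_T$. Then $\|F'\|\le2\|F\|$. By Lemma~\ref{l:model}(b) and~(c), $\|W^*F_T'\|$ is at most a negligible multiple of $\|F_T\|$.
As $\Phi F'=\Phi F-\Psi v$, we deduce from \eqref{e:phi} that
\[
 \sqrt2\|F\|^2=\langle f,\Phi F'\rangle\le\|\Phi F'\|_2\lesssim\sqrt\theta\,\|F\|.
\]
Therefore $N\int_\Omega|\hat f|^2\,d\mu\asymp\|F\|^2\lesssim\theta$. Finally, split the first formula of \eqref{e:schur} into integrals over $\Omega$ and its complement, and apply the Cauchy--Schwarz inequality to each.
Together with \eqref{e:gaps} this gives
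\[
 |f(x)|\lesssim\sqrt{\theta N}+\sqrt{N/s}\lesssim\sqrt{N/s}
\]
for every $x\in S^d$. Hence $\|E_0\|_L^2\lesssim N/s$.
\end{proof}

\end{document}
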